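\documentclass{article}
\usepackage{fullpage,amsmath,amssymb,amsthm,url}
\usepackage[ruled,linesnumbered]{algorithm2e}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\Oh}{\mathcal{O}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\cl}{cl}

\title{Almost-Linear Time Algorithms for\\ Maximal $k$-Connected Subgraphs of Directed Graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The maximal $k$-edge-connected and $k$-vertex-connected subgraphs of a directed graph refine its strongly connected components to parts that survive $k-1$ failures. Strongly connected components can be found in linear time. For $k=2$, to our knowledge, the best bound on a graph with $n$ vertices and $m$ edges is $\Oh(\min\{m^{3/2},n^2\})$ [Henzinger et al., 2015; Chechik et al., 2017], and it has been open whether one can get close to linear time.

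We show that one can. We give randomized algorithms that compute the maximal $k$-edge-connected subgraphs in $k^2m^{1+o(1)}$ time and the maximal $k$-vertex-connected subgraphs in $k^{\Oh(1)}m^{1+o(1)}$ time. For every $k=m^{o(1)}$ both bounds are optimal up to subpolynomial factors. Within the same total time, the algorithms maintain these subgraphs under any fixed sequence of edge deletions.

In the algorithm of Sornat, Vassilevska Williams and Xu for the Schulze voting method, a decremental data structure exposes the vertex sets that no edge enters. We build a deterministic decremental data structure that exposes vertex sets entered by fewer than $k$ edges.
\end{abstract}

\section{Introduction}

This paper is about splitting a directed graph into its highly connected parts. A directed graph is \emph{$k$-edge-connected} if it stays strongly connected after the removal of any $k-1$ or fewer edges. It is \emph{$k$-vertex-connected} if it has more than $k$ vertices and stays strongly connected after the removal of any $k-1$ or fewer vertices. The task is to list the inclusion-maximal vertex sets that induce such a graph.

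The textbook algorithm finds a cut of size less than $k$, splits the graph along it, and repeats. A split removes edges, which may create new small cuts, so there can be $\Omega(n)$ successive rounds. Even with a near-linear time cut algorithm~\cite{Gab95}, this takes about $mn$ time. Three papers improved on this bound.
\begin{itemize}
\item Henzinger, Krinninger and Loitzenbauer~\cite{HKL15} obtained $\Oh(n^2)$ time for both problems when $k=2$. For larger constant $k$ their bounds are $\Oh(n^2\log n)$ for edge connectivity and $\Oh(n^3)$ for vertex connectivity.
\item Chechik, Hansen, Italiano, Loitzenbauer and Parotsidis~\cite{CHILP17} obtained $\Oh(m^{3/2})$ time for both problems when $k=2$, and $\Oh(m^{3/2}\log n)$ time for edge connectivity with constant $k$.
\item Forster, Nanongkai, Saranurak, Yang and Yingchareonthawornchai~\cite{FNSYY20} used randomization to make the dependence on $k$ in the last bound polynomial.
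\end{itemize}

The exponent $3/2$ comes from local search. Each deleted edge may have created a small cut nearby, and the search around it has to be abandoned after about $\sqrt m$ steps. In undirected graphs the case $k=2$ takes linear time~\cite{Tar72}, and edge connectivity takes almost-linear time for every constant $k$~\cite{SY23}. The directed case has remained open, already for $k=2$.

\subsection{Our Contribution}

Throughout, the input has no isolated vertices and $k\le m$.

\paragraph{New algorithms.}
We solve both problems in almost-linear time for all $k=m^{o(1)}$.

\begin{theorem}\label{thm:intro}
With high probability, the maximal $k$-edge-connected subgraphs of a directed graph can be computed in $k^2m^{1+o(1)}$ time, and its maximal $k$-vertex-connected subgraphs in $k^{\Oh(1)}m^{1+o(1)}$ time.
\end{theorem}

This is a special case of Theorem~\ref{thm:main}, which maintains the subgraphs under edge deletions in the same total time. Thus, in a graph with weighted edges, one sweep in order of weight gives the decomposition at every weight threshold. The results also apply to undirected graphs, by replacing each edge with two opposite edges.

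\paragraph{From in-degree zero to in-degree below $k$.}
Sornat, Vassilevska Williams and Xu~\cite{SVX21} compute the winners of the Schulze method by deleting edges one after another and following the strongly connected components (SCCs) of in-degree zero. They do not recompute the components. A decremental SCC structure~\cite{BPW19} tells them when a component breaks, and they pay only for the smaller parts. Like them, we replace recomputation by a decremental structure, here for sets of in-degree less than $k$. This needs three ingredients.
\begin{enumerate}
\item A counterpart of decremental SCCs for the \emph{residual graph} of a flow, in a network whose capacities decrease (Section~\ref{sec:tight}).
\item A deterministic \emph{monitor} that watches many terminals at once, and reports each of them as soon as it lies in a small set with few entering edges (Section~\ref{sec:monitor}). Watching $m/\nu$ terminals for sets of volume $\nu$ costs $km^{1+o(1)}$ in total, however the deletions are distributed.
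\item A rule for choosing cuts that does not depend on the terminals (Section~\ref{sec:all}). The terminals are random, and the cuts we find cause further deletions. Without such a rule, the deletions would be correlated with the sample.
\end{enumerate}

\subsection{Related Work}

\paragraph{Decremental algorithms.}
Van den Brand et al.~\cite{BCK24} maintain SCCs and thresholded minimum-cost flow under deletions, using a dual interior point method driven by a min-ratio cut data structure. Section~\ref{sec:tight} follows their approach and uses that data structure as a black box. We give our own potential argument, because our network grows, and because we must carry on after a deletion that would make it infeasible. Other recent uses of the data structure include~\cite{Li26,CLMW26}. Georgiadis et al.~\cite{GHIKP17} treat $2$-connectivity of directed graphs under deletions, in $\Oh(mn\log n)$ total time.

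\paragraph{Directed minimum cuts.}
Cen et al.~\cite{CLNPQS21} add light edges from a root to all vertices in order to favor cuts with a small side. Mosenzon~\cite{Mos25} and Quanrud~\cite{Qua25} approximate a minimum directed cut in almost-linear time by divide and conquer over sampled terminals, shrinking the graph as the terminal set shrinks. Our tree of terminals is taken from this line of work. Those algorithms are static. The point of Section~\ref{sec:monitor} is that the shrunken graphs can be kept small under deletions while never losing a vertex.

\paragraph{Other notions.}
One may instead group vertices that are joined by $k$ edge-disjoint paths in the \emph{whole} graph. This is a different problem, which takes linear time for $k=2$~\cite{GILP15}. For maximal $k$-edge-connected subgraphs of weighted undirected graphs, see~\cite{NS23}.

\section{Preliminaries}\label{sec:prelim}

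Graphs are directed and have no loops, unless stated otherwise. We write $E^-(X)$ and $E^+(X)$ for the edges entering and leaving a vertex set $X$. For a function $w$ we write $w(X)=\sum_{v\in X}w(v)$. We let $z^+=\max\{z,0\}$ and $z^-=\max\{-z,0\}$.

\paragraph{Sides.}
We treat the \emph{edge version} and the \emph{vertex version} together, and ``$k$-connected'' refers to the version at hand. Parallel edges are allowed in the edge version. They are irrelevant to the vertex version, so there we assume that there are none.

Let $L\subseteq U\subseteq V(G)$. In the edge version, $\cl(L)=L$ and the \emph{order} $\ord(L)$ is the number of edges from $U\setminus L$ to $L$. In the vertex version, $\cl(L)$ consists of $L$ and its in-neighbors in $U$, and $\ord(L)=|\cl(L)\setminus L|$. A nonempty $L$ is an \emph{in-side} of $U$ if $\cl(L)\ne U$, and its \emph{opposite} is $U\setminus\cl(L)$. \emph{Out-sides} are the in-sides of the reversed graph. The following facts are standard.
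\begin{itemize}
\item For each direction, $\ord$ is submodular and $\cl(L\cup L')=\cl(L)\cup\cl(L')$.
\item The opposite of a side is a side of the other direction, and its order is no larger.
\item The order does not increase when edges are deleted, or when vertices are removed from both $U$ and $L$.
\item $G[U]$ is $k$-connected if and only if no side has order less than $k$ and, in the vertex version, $|U|>k$.
\end{itemize}

\paragraph{Flows.}
A \emph{network} has positive integer capacities $c$ and integer balances $b$ that sum to zero. A flow $x$ is \emph{feasible} if $0\le x\le c$ and $b(v)+x(E^-(v))-x(E^+(v))=0$ for every vertex $v$. For any feasible flow,
\[
f(X):=b(X)+c(E^-(X))=(c-x)(E^-(X))+x(E^+(X)).
\]
A proper subset $X$ of the vertices is \emph{tight} if $f(X)=0$. An edge is \emph{forced} if it is saturated in all feasible flows or empty in all feasible flows. We use three standard facts (see~\cite{Sch03}).
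\begin{itemize}
\item A feasible flow exists if and only if the submodular function $f$ is nonnegative.
\item The feasible flows form an integral polytope.
\item In a feasible network, an edge is always saturated if and only if it enters a tight set, and always empty if and only if it leaves a tight set.
\end{itemize}
In other words, the forced edges are those that join different SCCs of the residual graph.

\section{Warm-up}

We keep a family of vertex sets called \emph{pieces}, initially $\{V(G)\}$. To \emph{split} a piece $U$ along a side $L$ of order less than $k$ is to replace it by $\cl(L)$ and $U\setminus L$. In the vertex version we only split pieces with more than $k$ vertices. The \emph{size} of a piece $U$ is $2|U|+2|E(G[U])|$. The first proposition is folklore.

\begin{proposition}\label{prop:split}
Consider any sequence of splits and edge deletions.
\begin{enumerate}
\item There are at most $n$ splits. A split increases the total size of the pieces by at most $2k^2$ in the vertex version, and does not increase it in the edge version.
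\item Suppose that every piece is $k$-connected or, in the vertex version, has at most $k$ vertices. Then the $k$-connected pieces are exactly the maximal $k$-connected subgraphs.
\end{enumerate}
\end{proposition}
\begin{proof}
In the edge version the pieces partition the vertices, which gives the first item. In the vertex version the two new pieces share fewer than $k$ vertices, and each is smaller than $U$. Hence a split duplicates fewer than $k$ vertices and at most $k(k-1)$ edges, and it decreases $\sum_U(|U|-k)^+$ by at least one.

A $k$-connected subgraph cannot meet both $L$ and its opposite, so it lies in one of the two new pieces. A subgraph that is $k$-connected now was $k$-connected before all deletions so far, so it lies in some piece. Two pieces are disjoint in the edge version and share fewer than $k$ vertices in the vertex version. So no $k$-connected piece lies inside another piece, and the second item follows.
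\end{proof}

The second proposition lets us confine the search for cuts to a region. The region has to be better than its supersets, but it need not be better than its subsets. This is why our regions will never have to shrink.

\begin{proposition}\label{prop:restrict}
Let $h\ge0$ be a submodular function on the subsets of $P$, let $T$ be a set and let $D\ge1$. Suppose that $R\subseteq P$ satisfies
\begin{equation}\label{eq:region}
h(X)-h(R)>D\,|T\cap(X\setminus R)|\qquad\text{whenever }R\subsetneq X\subseteq P.
\end{equation}
If $t\in T$, $t\in S\subseteq P$ and $h(S)\le D$, then $t\in R$ and $h(S\cap R)\le h(S)$.
\end{proposition}
\begin{proof}
This is trivial if $S\subseteq R$. Otherwise, submodularity and~\eqref{eq:region} give
\[
0\le h(S\cap R)\le h(S)-\bigl(h(S\cup R)-h(R)\bigr)<h(S)-D\,|T\cap(S\setminus R)|.
\]
As $h(S)\le D$, the set $T\cap(S\setminus R)$ is empty.
\end{proof}

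\section{Maintaining Tight Sets}\label{sec:tight}

Let $N$ be larger than a suitable constant, and let $Q=N^4$. A \emph{guarded network} starts as a single root $r$, whose balance is always chosen to make the balances sum to zero. It is changed by three operations.
\begin{itemize}
\item \texttt{ADD-VERTEX}$(v)$ creates $v$ with $|b(v)|\le N$. It also creates a \emph{guard edge} $(r,v)$ and a \emph{return edge} $(v,r)$, both of capacity $Q$. We call $v$ \emph{guarded} until \texttt{SHRINK} is called on its guard edge.
\item \texttt{ADD-EDGE}$(a,v)$ creates an edge of capacity at most $N$. Its head $v$ must be guarded.
\item \texttt{SHRINK}$(e)$ lowers the capacity of $e$ as far as feasibility allows, and discards $e$ if the capacity reaches zero. It is called at most once per edge, and never on a return edge.
\end{itemize}
Let $R$ be the union of all tight sets.

\begin{theorem}\label{thm:tight}
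If at most $N$ vertices and $N$ edges are created, then $R$ can be maintained explicitly and deterministically in $N^{1+o(1)}$ total time.
\end{theorem}

\begin{lemma}\label{lem:guarded}
A guarded network always has a feasible flow that sends at most $2N^2$ along every guard edge and return edge. Moreover:
\begin{enumerate}
\item No tight set contains $r$ or a guarded vertex.
\item Tight sets stay tight, and forced edges stay forced at the same value.
\item $R$ is tight and only grows, and $v\in R$ if and only if the return edge of $v$ is forced.
\item After \texttt{SHRINK}$(e)$, either $e$ is discarded or its head is in $R$.
\end{enumerate}
\end{lemma}
\begin{proof}
Every operation preserves feasibility. In a feasible flow, cancel flow between the guard edge and the return edge of each vertex $v$ until one of them is empty. The other then carries at most $|b(v)|+N^2\le2N^2$.

A proper subset containing $r$ is entered by a return edge. A set containing a guarded vertex but not $r$ is entered by a guard edge of capacity $Q$. These edges are not saturated in the flow above, which proves item~1. By item~1, insertions do not change $f$ on tight sets, and \texttt{SHRINK} does not increase $f$. This gives item~2.

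Since $f$ is submodular and nonnegative, and tight sets avoid $r$, their union is tight. A return edge cannot be always saturated, and it leaves a tight set exactly when its tail is in $R$. This gives item~3. If $e$ survives \texttt{SHRINK}, then it is always saturated and so enters a tight set.
\end{proof}

We rely on the min-ratio cut data structure of van den Brand et al. In an undirected graph, $\partial C$ denotes the set of edges with exactly one end in $C$.

\begin{theorem}[{\cite[Definition~5.2 and Theorem~5.4]{BCK24}}]\label{thm:mrc}
Consider a connected undirected multigraph with $\Oh(N)$ vertices and edges and with capacities $u$ between $N^{-\Oh(1)}$ and $N^{\Oh(1)}$. Let $g$ be a polynomially bounded vector on the vertices with sum zero, and let $\eps>0$. For some $\alpha=N^{o(1)}$, a deterministic data structure maintains a vector $y$ on the vertices and supports the following.
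\begin{itemize}
\item Inserting or deleting an edge, moving an amount of $g$ from one vertex to another, and reading an entry of $y$.
\item After each update it returns numbers $\bar g\le0$ and $\bar u>0$ and holds an implicit set $C$. They satisfy $g(C)=\bar g$ and $u(\partial C)\le\bar u$, and $g(C')\ge\alpha(\bar g/\bar u)\,u(\partial C')$ for every set $C'$.
\item \texttt{TOGGLE}$(\eta)$, for $0<\eta\le1/\bar u$, adds $\eta$ to $y$ on $C$. It reports a set of edges that includes every $e=\{a,v\}$ for which $u_e(y_v-y_a)$ has changed by at least $\eps$ since $e$ was inserted or last reported.
\end{itemize}
Initialization takes $N^{1+o(1)}$ time, and each operation or report takes amortized $N^{o(1)}$ time. During $j$ toggles at most $jN^{o(1)}/\eps$ edges are reported.
\end{theorem}

\paragraph{The potential.}
Every edge is either \emph{active} or \emph{fixed} at flow $0$ or $c_e$. We will only fix forced edges. The \emph{active network} consists of the active edges $A$, with balances $b_A$ that account for the flow on the fixed edges. It has the same feasible flows as the whole network, and we write $f_A$ for its cut function.

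We keep a number $y_v$ for every vertex. For $e=(a,v)$ let $z_e=y_v-y_a$. For every feasible flow $x$,
\begin{equation}\label{eq:gap}
\Gamma:=\sum_v b_A(v)y_v+\sum_{e\in A}c_ez_e^+=\sum_{e\in A}\bigl((c_e-x_e)z_e^++x_ez_e^-\bigr)\ge0 .
\end{equation}
Our potential is
\[
\Psi=\Gamma-\frac12\sum_{e\in A}\ln(1+c_e|z_e|)=\sum_vb_A(v)y_v+\sum_{e\in A}\psi_{c_e}(z_e),
\qquad \psi_c(z)=cz^+-\tfrac12\ln(1+c|z|).
\]
Let $\rho_c(z)=1/(2|z|+2/c)$. Then $\psi_c'(z)=\rho_c(z)$ for $z\le0$, $\psi_c'(z)=c-\rho_c(z)$ for $z\ge0$, and $\psi_c''=2\rho_c^2$.

Set $\eps=1/(100\alpha)$ and $\Lambda=N^2$. Each active edge stores three numbers:
\begin{itemize}
\item an earlier value $\hat z_e$ of $z_e$, with $|\hat z_e|\le\Lambda$;
\item a dyadic number $u_e$ of $\Oh(\log N)$ bits with $(1-\eps)\rho_{c_e}(\hat z_e)\le u_e\le\rho_{c_e}(\hat z_e)$;
\item the value $\hat x_e$, which is $u_e$ if $\hat z_e\le0$ and $c_e-u_e$ otherwise.
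\end{itemize}
Thus $\min\{\hat x_e,c_e-\hat x_e\}=u_e\ge1/(3\Lambda)$.

We run Theorem~\ref{thm:mrc} on the active edges, with capacities $u_e$ and with
\[
g(v)=b_A(v)+\hat x(E^-(v)\cap A)-\hat x(E^+(v)\cap A).
\]
A change to one edge or one new vertex changes $g$ in two entries. All $N$ vertices are allocated in advance. To keep the graph connected we join them to $r$ by permanent auxiliary edges of total capacity between $1/(6\Lambda)$ and $1/(3\Lambda)$. These edges play no other role. Each vertex has a stored offset, so that we can choose the initial value of $y_v$.

\begin{algorithm}[ht]
\caption{Maintaining a guarded network}\label{alg:tight}
\texttt{REFRESH}$(e)$: if $|z_e|>\Lambda$, fix $e$ at $c_e$ when $z_e>0$ and at $0$ when $z_e<0$. Otherwise set $\hat z_e\gets z_e$, recompute $u_e$ and $\hat x_e$, and reinsert $e$\;
\texttt{SETTLE}: while $\bar g\le-12\eps\bar u$, call \texttt{TOGGLE}$(\eta)$ for the power of two $\eta$ with $\eps/2<\eta\bar u\le\eps$, and refresh the reported active edges\;
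\texttt{ADD-VERTEX}$(v)$: set $y_v\gets y_r$, make both new edges active, refresh them, and settle\;
\texttt{ADD-EDGE}$(a,v)$: if $a\in R$, fix the edge at $0$. Otherwise make it active, refresh it, and settle\;
\texttt{SHRINK}$(e)$: while $e$ is active, decrease $c_e$ by $\lceil(c_e-\hat x_e)/2\rceil$, discard $e$ if $c_e=0$ and refresh it otherwise, and settle. Afterwards, if $e$ is fixed at $0$, discard it\;
\end{algorithm}

The operations are given in Algorithm~\ref{alg:tight}. A vertex is added to $R$ when its return edge becomes fixed. Before each toggle, every active edge satisfies $u_e|z_e-\hat z_e|\le\eps$.

\begin{lemma}\label{lem:toggle}
Each toggle decreases $\Psi$ by at least $3\eps^2$.
\end{lemma}
\begin{proof}
Let $\Delta_e$ be the change of $z_e$. Then $\sum_{e\in A}u_e|\Delta_e|\le\eta\bar u\le\eps$. So every $\zeta$ between the old and the new value of $z_e$ satisfies $u_e|\zeta-\hat z_e|\le2\eps$.

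Write $\hat\rho=\rho_{c_e}(\hat z_e)$, so that $\hat\rho|\zeta-\hat z_e|\le2.03\eps$. The function $1/\rho_{c_e}$ is $2$-Lipschitz and $\eps\le1/100$. Hence $\psi_{c_e}''\le2.18\hat\rho^2$ between $\hat z_e$ and $\zeta$, and
\[
|\psi_{c_e}'(\zeta)-\hat x_e|\le2.18\cdot2.03\,\eps\hat\rho+\eps\hat\rho\le6\eps u_e .
\]
By the mean value theorem, $\Psi$ changes by at most $\eta\bar g+6\eps\eta\bar u\le-6\eps\eta\bar u\le-3\eps^2$.
\end{proof}

\begin{lemma}\label{lem:settled}
Suppose that all fixed edges are forced and that \texttt{SETTLE} has just finished. Then no active edge is forced. Moreover, decreasing the capacity of an active edge $e$ by $\lceil(c_e-\hat x_e)/2\rceil$ preserves feasibility.
\end{lemma}
\begin{proof}
Let $C$ be a set that some active edge enters or leaves, and let $u(C)$ denote the sum of $u_e$ over all such edges. The auxiliary edges have total capacity at most $u(C)$. Theorem~\ref{thm:mrc} therefore gives $g(C)\ge-12\alpha\eps\cdot2u(C)\ge-u(C)/2$. Put
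\[
s(C)=(c-\hat x)(E^-(C)\cap A)+\hat x(E^+(C)\cap A)\ge u(C).
\]
Then $f_A(C)=g(C)+s(C)\ge s(C)/2>0$. So no active edge enters or leaves a tight set of the active network. If $e$ enters $C$, then the integer $f_A(C)$ is at least $(c_e-\hat x_e)/2$, so $f_A$ stays nonnegative after the decrease.
\end{proof}

\begin{lemma}\label{lem:invariant}
Let $\ell=\ln(1+4Q\Lambda)$. At all times, every fixed edge is forced at its fixed value, every active edge has $|z_e|\le4\Lambda$, and $\Gamma<\Lambda$. The increases of $\Psi$ sum to at most $N(1+\ell)$.
\end{lemma}
\begin{proof}
We use induction over the steps of the algorithm. By Lemmas~\ref{lem:guarded} and~\ref{lem:settled}, the network stays feasible, and the maintained set $R$ is correct after each call to \texttt{SETTLE}.

Suppose that \texttt{REFRESH} fixes $e$. Then $|z_e|>\Lambda>\Gamma$. By~\eqref{eq:gap}, every integral feasible flow has the chosen value on $e$, and hence so does every feasible flow. An edge fixed by \texttt{ADD-EDGE} leaves the tight set $R$. Both kinds of edges stay forced by Lemma~\ref{lem:guarded}.

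An active edge that has been refreshed satisfies $|z_e|\le\Lambda+2\eps/u_e\le2\Lambda$. Each end of a new active edge is $r$ or has an active return edge, so a new edge satisfies $|z_e|\le4\Lambda$.

Now consider the steps that can increase $\Psi$. Toggles do not, and \texttt{ADD-VERTEX} leaves $\Psi$ unchanged.
\begin{itemize}
\item \emph{A new active edge $e=(a,v)$.} Apply~\eqref{eq:gap} to the flow of Lemma~\ref{lem:guarded}. The guard edge of $v$ is active, so $y_v-y_r\le\Gamma/(Q-2N^2)$. If $a\neq r$, its return edge is active, so the same bound holds for $y_r-y_a$. Thus $\Psi$ increases by at most $c_ez_e^+\le2N^3/(N^4-2N^2)\le1$.
\item \emph{A capacity decrease from $c$ to $c'>0$.} Here $\Gamma$ does not increase, so $\Psi$ increases by at most $\frac12\ln(c/c')$. For one edge these amounts sum to at most $\frac12\ln Q\le\ell/2$.
\item \emph{An active edge is fixed or discarded.} By~\eqref{eq:gap}, $\Gamma$ does not increase. So $\Psi$ increases by at most $\ell/2$.
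\end{itemize}
Each edge therefore contributes at most $1+\ell$. Initially $\Psi=0$, so $\Gamma\le\Psi+N\ell/2\le N(1+3\ell/2)<\Lambda$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:tight}]
Correctness follows from Lemmas~\ref{lem:guarded}, \ref{lem:settled} and~\ref{lem:invariant}. Since $\Psi\ge-N\ell/2$, the decreases of $\Psi$ sum to $\Oh(N\log N)$. By Lemma~\ref{lem:toggle} there are $\Oh(N\eps^{-2}\log N)=N^{1+o(1)}$ toggles, and hence $N^{1+o(1)}$ reports.

It remains to count the iterations of \texttt{SHRINK}. Let $d$ be the decrease of $c_e$ in one iteration. If $c_e\hat z_e\le1$, then $d\ge c_e/9$, which happens $\Oh(\log N)$ times per edge. Otherwise $u_e\ge(1-\eps)/(4\hat z_e)$, so $d\ge1/(9\hat z_e)$ and $z_e\ge0.95\hat z_e$. For $z>0$ the derivative of $\psi_c(z)$ with respect to $c$ is at least $z/2$. So in this case $\Psi$ falls by at least $dz_e/2\ge1/20$. Altogether there are $\Oh(N\log N)$ iterations.

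Each step size $\eta$ is a power of two in a polynomial range, so all numbers that we store have $\Oh(\log N)$ bits.
\end{proof}

\section{Watching Many Terminals}\label{sec:monitor}

In this section the input is a graph with a root $r$, a nonempty set of terminals $T\subseteq V\setminus\{r\}$, and an integer $D\ge1$. Edges have integer capacities between $1$ and $D+1$. Each vertex has a positive integer weight $w(v)$ that is at least its initial in-degree. For $X\subseteq V\setminus\{r\}$ let
\[
h(X)=c(E^-(X))+w(X).
\]
A terminal $t$ is \emph{weak} if $h(X)\le D$ for some $X\ni t$. A weak terminal stays weak when edges are deleted.

\begin{theorem}\label{thm:monitor}
There is a deterministic data structure, called a \emph{monitor}, that processes edge deletions and reports each terminal as soon as it is weak. Its total time is $(w(V)+D|T|)^{1+o(1)}$. Given a weak terminal $t$, it finds a set $X\ni t$ minimizing $h$ in $D^{1+o(1)}$ time.
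\end{theorem}

We first maintain one region as in Proposition~\ref{prop:restrict}.

\begin{lemma}\label{lem:region}
Let $T'\subseteq T$. Let $P\subseteq V\setminus\{r\}$ be a set that grows online, with a known bound $w(P)\le W$. Given the deletions of edges with head in $P$, we can maintain a growing set $R\subseteq P$ that satisfies~\eqref{eq:region} for $T'$ and has $h(R)\le D|R\cap T'|$. The total time is $(W+D)^{1+o(1)}$.
\end{lemma}
\begin{proof}
We use a guarded network with $N=\Theta(W+D)$. It contains $P$ and the in-neighbors of $P$. The balance of $v\ne r$ is $\min\{w(v),N\}$, minus $D$ if $v\in T'$.

When $v$ joins $P$, we create $v$ and its in-neighbors if they are not yet present. We then add the current edges entering $v$, and shrink the guard edge of $v$. When an edge with head in $P$ is deleted, we shrink it. This creates $\Oh(W)$ vertices and edges, so Theorem~\ref{thm:tight} gives the time bound. Vertices outside $P$ are guarded, so $R\subseteq P$.

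For $X\subseteq P$, let $p(X)$ be the remaining capacity of the shrunk edges that enter $X$. Then
\[
f(X)=h(X)-D|X\cap T'|+p(X).
\]
Since $f(R)=0$, we get $h(R)\le D|R\cap T'|$. Now let $R\subsetneq X\subseteq P$. Then $f(X)>0=f(R)$. All surviving shrunk edges have their heads in $R$, so $p(X)\le p(R)$. Subtracting the expressions for $f(X)$ and $f(R)$ gives~\eqref{eq:region}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:monitor}]
Build a balanced binary tree whose leaves are the terminals, and let $T_i$ be the set of terminals below node $i$. Node $i$ runs Lemma~\ref{lem:region} with $T'=T_i$ and maintains a region $R_i$. At the top node, $P=V\setminus\{r\}$. At every other node, $P$ is the region of the parent. Each edge keeps a list of the nodes that contain it, so a deletion is sent only to those nodes. New vertices of a region are passed to the children.

We have $w(R_i)\le h(R_i)\le D|T_i|$. So we may take $W=w(V)$ at the top node and $W=D|T_i|$ at each child of $i$. The values $W+D$ sum to $\Oh(w(V)+D|T|\log(2|T|))$, which gives the time bound.

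Let $R_t$ be the region at leaf $t$. We report $t$ when $R_t$ becomes nonempty. In that case $0<h(R_t)\le D|R_t\cap\{t\}|$, so $t$ is weak. Conversely, let $t\in S$ and $h(S)\le D$. Applying Proposition~\ref{prop:restrict} along the path from the top node to $t$ shows that $t\in R_t$ and $h(S\cap R_t)\le h(S)$.

In particular, some minimizer lies inside $R_t$. To find it, contract $V\setminus R_t$ into a source, join the source to each $v\in R_t$ with capacity $w(v)$, and take the sink side of a minimum cut to $t$. We need only the edges with head in $R_t$, so this graph has size $\Oh(w(R_t))=\Oh(D)$. Maximum flow with polynomially bounded capacities takes deterministic almost-linear time~\cite{BCK23}.
\end{proof}

\section{Finding All Maximal Subgraphs}\label{sec:all}

\begin{theorem}\label{thm:main}
Let $G$ be a directed graph with $m$ edges, subject to a sequence of edge deletions that is revealed online and does not depend on the random choices of the algorithm. With probability $1-\Oh(m^{-3})$, we can maintain the maximal $k$-edge-connected subgraphs explicitly in $k^2m^{1+o(1)}$ total time. The same holds for the maximal $k$-vertex-connected subgraphs, with total time $k^{\Oh(1)}m^{1+o(1)}$.
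\end{theorem}

Each piece is handled by a \emph{phase}. A phase starts with a piece $V_0$, cuts small sides off it, and ends when a constant fraction has been removed. At its start we set $w(v)=\deg(v)+2$, where $\deg$ counts entering and leaving edges in $G[V_0]$. These weights stay fixed during the phase, and $M=w(V_0)$ is the initial size of the piece. We write $U$ for the part of $V_0$ that remains. The phase continues only while $w(U)>0.95M$.

In the vertex version, pieces with $M<60k^2$ are handled directly. Initially and after each deletion we split them exhaustively, using any polynomial-time vertex cut algorithm. This costs $k^{\Oh(1)}$ in total for each such piece. In all other phases of the vertex version, any set of at most $2k$ vertices has weight at most $M/2+6k^2\le0.6M$. In particular $|U|>k$. In both versions, sets $L,L'\subseteq U$ of order less than $k$ therefore satisfy
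\begin{equation}\label{eq:closure}
w(\cl(L)\cup\cl(L'))\le w(L\cup L')+0.6M.
\end{equation}

\paragraph{The monitors.}
We sample vertices of $V_0$ independently, with probabilities proportional to $w$. We draw $\lceil30\ln m\rceil$ \emph{roots}. For each power of two $\nu$ with $4\le\nu\le M$, we draw $\lceil30(M/\nu)\ln m\rceil$ terminals, which form the set $T_\nu$.

A \emph{type} is a triple $(\lambda,\nu,\sigma)$ with $0\le\lambda<k$, with $\nu$ as above, and with $\sigma\in\{\text{in},\text{out}\}$. Types are ordered lexicographically. For each type and each root $r$ we run a monitor with terminals $T_\nu\setminus\{r\}$, if this set is nonempty, and with $D=(\lambda+1)\nu-1$. Its graph has vertex set $V_0$ and the current edges of $G[U]$, reversed if $\sigma=\text{out}$.

In the edge version, every edge has capacity $\nu$. In the vertex version, we replace $v$ by a vertex $v_1$ of weight $w(v)-1$ and a vertex $v_2$ of weight $1$. We add an edge $(v_1,v_2)$ of capacity $\nu-1$ and an edge $(v_2,v_1)$ of capacity $D+1$. An edge $(a,v)$ becomes an edge $(a_2,v_1)$ of capacity $D+1$. The root is $r_2$, and terminal $t$ is represented by $t_1$. If $h(X)\le D$ and $L=\{v:v_1\in X\}$, then $X$ contains $v_2$ for all $v\in\cl(L)$. Also $h(X)\ge\nu\ord(L)+w(L)$, with equality when $X$ contains no other $v_2$.

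An \emph{alarm} of a given type is a pair $(r,t)$ with $r,t\in U$ such that $t$ is weak in the monitor of that type and root. Vertices outside $U$ are isolated, so dropping them from a set only lowers $h$. Hence, in both versions, $(r,t)$ is an alarm exactly when some $\sigma$-side $L$ of $U$ satisfies
\begin{equation}\label{eq:alarm}
t\in L,\qquad r\notin\cl(L),\qquad\nu\ord(L)+w(L)<(\lambda+1)\nu .
\end{equation}
To \emph{query} an alarm is to obtain such a side minimizing $\nu\ord(L)+w(L)$, using Theorem~\ref{thm:monitor}.

\begin{algorithm}[ht]
\caption{One phase}\label{alg:phase}
$U\gets V_0$; sample the roots and terminals and build the monitors\;
\While{true}{
 \If{there is no alarm}{
  wait for the next deletion in $G[U]$, pass it to the monitors, and repeat the loop\;
 }
 let $(\lambda,\nu,\sigma)$ be the first type that has an alarm\;
 \If{$\nu>M/20$}{
  query one alarm of this type to get $L$; start phases on $\cl(L)$ and $U\setminus L$; \textbf{stop}\;
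 }
 query all alarms of this type\;
 \For{every distinct inclusion-minimal answer $L$}{
  start a phase on $\cl(L)$; set $U\gets U\setminus L$; delete the edges at $L$ from the monitors\;
  \lIf{$w(U)\le0.95M$}{start a phase on $U$ and \textbf{stop}}
 }
}
\end{algorithm}

Algorithm~\ref{alg:phase} describes a phase. An iteration of its main loop that makes a query is called a \emph{round}.

To analyze it, suppose that the least order $\lambda^*$ of a side of $U$ is less than $k$. Call the sides of this order \emph{minimum sides}. Let $\nu^*$ be the least power of two such that some minimum side has weight less than $\nu^*$. Every minimum side then has weight at least $\nu^*/2$.

\begin{lemma}\label{lem:sides}
Suppose that $w(U)>0.95M$ and $\lambda^*<k$.
\begin{enumerate}
\item We have $4\le\nu^*\le M$. If a minimum side is a lightest one, or has weight less than $M/20$, then its opposite has weight at least $M/6$.
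\item If $\nu^*\le M/20$, then any two intersecting minimum $\sigma$-sides of weight less than $\nu^*$ intersect in a minimum $\sigma$-side.
\end{enumerate}
\end{lemma}
\begin{proof}
The opposite of a minimum side is a minimum side. So a lightest minimum side has weight between $2$ and $M/2$, which bounds $\nu^*$. By~\eqref{eq:closure}, a minimum side and its opposite together weigh more than $0.35M$. This proves item~1.

Let $L$ and $L'$ be as in item~2. By~\eqref{eq:closure}, $w(\cl(L\cup L'))<0.7M<w(U)$. So $L\cup L'$ is a side, and its order is at least $\lambda^*$. By submodularity, the side $L\cap L'$ has order at most $\lambda^*$.
\end{proof}

We compare the algorithm with an \emph{ideal phase}, which uses no randomness. The ideal phase waits for deletions while $G[U]$ is $k$-connected. Otherwise it performs one of two kinds of rounds.
\begin{itemize}
\item If $\nu^*\le M/20$, let $\sigma^*$ be the first direction that has a minimum side of weight less than $\nu^*$. The \emph{critical} sides are the inclusion-minimal minimum $\sigma^*$-sides of weight less than $\nu^*$. They are disjoint by Lemma~\ref{lem:sides}. The ideal phase removes all of them from $U$, and ends if $w(U)\le0.95M$.
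\item If $\nu^*>M/20$, one fixed lightest minimum side is \emph{critical}, and the ideal phase ends.
\end{itemize}
The sample is \emph{good} if, in every round of the ideal phase, each critical side meets $T_{\nu^*}$ and has a root in its opposite.

\begin{lemma}\label{lem:good}
The sample is good with probability $1-\Oh(m^{-4})$. If it is good, then Algorithm~\ref{alg:phase} passes through the same sets $U$ between rounds as the ideal phase, and waits only when $G[U]$ is $k$-connected. All its splits are along sides of order less than $k$, and every phase that it starts has size at most $39M/40$.
\end{lemma}
\begin{proof}
The ideal phase does not depend on the sample, and it has at most $n+1=\Oh(m)$ critical sides in total. Each has weight at least $\nu^*/2$, and its opposite has weight at least $M/6$. So each violates the condition with probability at most $m^{-15}+m^{-5}$.

Assume that the sample is good and that the two processes have agreed so far. By~\eqref{eq:alarm}, there is no alarm if $G[U]$ is $k$-connected. Otherwise there is no alarm with $\lambda<\lambda^*$. For $\lambda=\lambda^*$, condition~\eqref{eq:alarm} says that $L$ is a minimum side of weight less than $\nu$ with $t\in L$ and $r\notin\cl(L)$. Each critical side causes an alarm. So the first type with an alarm has $\lambda=\lambda^*$ and $\nu=\nu^*$, and it has $\sigma=\sigma^*$ if $\nu^*\le M/20$.

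If $\nu^*>M/20$, the query returns a minimum side. Both this side and its opposite have weight more than $M/40$, so both new pieces have size at most $39M/40$.

Now let $\nu^*\le M/20$, and let $(r,t)$ be an alarm of this type. By Lemma~\ref{lem:sides}, among the minimum $\sigma^*$-sides of weight less than $\nu^*$ that contain $t$, there is one, $L_t$, that lies inside all the others. Since $\cl$ is monotone, $r\notin\cl(L_t)$, and so the query returns $L_t$. Every critical side equals $L_t$ for some alarm, and every $L_t$ contains a critical side. Hence the inclusion-minimal answers are exactly the critical sides.

When one of them, $L$, is removed, its order is still less than $k$. By~\eqref{eq:closure}, $w(\cl(L))<0.65M<w(U)$, so $L$ is still a side and the new piece is small enough. A phase started on $U$ has size at most $0.95M$.
\end{proof}

\begin{lemma}\label{lem:time}
A phase with a good sample takes $k^2M\,m^{o(1)}$ time, not counting the phases that it starts.
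\end{lemma}
\begin{proof}
There are $\Oh(k\log^2m)$ monitors. Each has total weight $M$ and $D|T_\nu|=\Oh(kM\log m)$. By Theorem~\ref{thm:monitor}, they take $k^2M\,m^{o(1)}$ time in total.

We claim that each alarm of each type is queried at most once. Suppose that $(r,t)$ is queried in a round of type $(\lambda,\nu,\sigma)$ that does not end the phase. The answer $L_t$ has weight less than $\nu$. It contains a critical side of weight at least $\nu/2$, which is removed in this round. At any later time of the phase at which $t\in U$, the set $L_t\cap U$ has order at most $\lambda$ and weight less than $\nu/2$. It is a side by~\eqref{eq:closure}. Thus either $\lambda^*<\lambda$, or $\lambda^*=\lambda$ and $\nu^*<\nu$. So this type is not chosen again while $t\in U$, which proves the claim. The queries to one monitor therefore cost $|T_\nu|D^{1+o(1)}=kM\,m^{o(1)}$.

An answer $L_t$ is inclusion-minimal exactly when it contains no queried terminal with a lighter answer. This is checked by scanning $L_t$. Each monitor keeps a list of its reported terminals, from which we discard invalid alarms lazily. Finding the first type with an alarm then costs amortized $\Oh(k\log^2m)$ per iteration, and there are $\Oh(M)$ iterations. The graph on $\cl(L)$ is built by scanning the edges at $L$ and, in the vertex version, looking up $\Oh(k^2)$ pairs of vertices.
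\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Start a phase on $V(G)$. Each edge keeps a list of the phases that contain it, and its deletion is passed to those phases. While all samples are good, Proposition~\ref{prop:split} shows that there are at most $n$ splits, and hence at most $2n+1$ phases. Each phase draws a fresh sample. By Lemma~\ref{lem:good} and a union bound, all samples are good with probability $1-\Oh(m^{-3})$.

In that case, whenever all phases are waiting, the $k$-connected pieces are the maximal $k$-connected subgraphs, by Lemma~\ref{lem:good} and Proposition~\ref{prop:split}.

Sizes shrink by a factor of at least $40/39$ from a phase to the phases that it starts, so the recursion has depth $\Oh(\log m)$. By Proposition~\ref{prop:split}, the phases at one depth have total size $\Oh(m)$ in the edge version and $\Oh(m+k^2n)$ in the vertex version. Lemma~\ref{lem:time} now gives both time bounds. The pieces that are handled directly add $k^{\Oh(1)}n$.
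\end{proof}

\section{Conclusions}

We gave almost-linear time algorithms for the maximal $k$-edge-connected and $k$-vertex-connected subgraphs of a directed graph when $k=m^{o(1)}$, both statically and under edge deletions.

Several questions remain. Randomness enters only through the choice of roots and terminals, and a deterministic way to choose them would derandomize both algorithms. The factor $m^{o(1)}$ comes from Theorem~\ref{thm:mrc} and from static maximum flow. We do not know how to reduce it to a polylogarithmic factor, even for $k=2$. Finally, our bounds grow polynomially with $k$, so almost-linear time for large $k$, and for graphs with large capacities, remains open.

\end{document}
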